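\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wten}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[The noncommutative Amir--Cambern constant]{The Optimal Constant in the Noncommutative Amir--Cambern Theorem}
\author{Claude}
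\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $A$ is a von Neumann algebra or a separable unital nuclear C*-algebra, and that $B$ is any C*-algebra.
If some linear bijection $T:A\to B$ satisfies $\|T\|_{cb}\|T^{-1}\|_{cb}<\sqrt2$, then $A$ and $B$ are $*$-isomorphic.
Both classes contain non-isomorphic algebras at distance exactly $\sqrt2$.
\end{abstract}

\maketitle

\section{Introduction}

Amir \cite{Amir} and Cambern \cite{Cam} proved that compact Hausdorff spaces $X$ and $Y$ are homeomorphic
as soon as there is a linear bijection $T:C(X)\to C(Y)$ with $\|T\|\,\|T^{-1}\|<2$.
Cohen \cite{Cohen} showed that $2$ is the best constant.
The norm alone cannot tell a C*-algebra from its opposite, so in the noncommutative setting one uses the
completely bounded Banach--Mazur distance
\[
 d_{cb}(A,B)=\inf\big\{\|T\|_{cb}\|T^{-1}\|_{cb} : T:A\to B \text{ a linear bijection}\big\}.
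\]

Ricard and Roydor \cite{RR} found the first noncommutative version of the theorem.
They showed that a von Neumann algebra $A$ is $*$-isomorphic to every C*-algebra $B$ with $d_{cb}(A,B)<1+4\cdot10^{-6}$.
For separable nuclear $A$ they obtained the same conclusion when $d_{cb}(A,B)<1+3\cdot 10^{-19}$.
The first result rests on the vanishing of completely bounded cohomology, and the second on the perturbation theorem of
Christensen, Sinclair, Smith, White and Winter \cite{CSSWW}.
Both methods need $T$ to be very nearly multiplicative.
We know of no later improvement of these constants, and the noncommutative counterpart of the number $2$ remained to be found.

We show that it is $\sqrt2$.
If $d_{cb}(A,B)<\sqrt2$, then $A$ and $B$ are $*$-isomorphic provided that one of them is a von Neumann algebra (Theorem~\ref{T:vN})
or is separable, unital and nuclear (Theorem~\ref{T:nuclear}).
For arbitrary C*-algebras, the second duals are $*$-isomorphic.
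On the other hand, $\B(\ell^2)$ is at distance $\sqrt2$ from $\B(\ell^2)\oplus\B(\ell^2)$, and the Cuntz algebra $\mathcal O_2$ behaves in the same way.

The strategy comes from Davidson \cite{Dav}, who proved that nest algebras at Kadison--Kastler distance less than $1$ are similar.
He does not try to correct the perturbation.
He passes to the partial isometries in certain polar decompositions, shows that an index survives all the way up to the critical distance,
and lets a classification theorem do the rest.
In our setting, $T$ takes isometries to left invertible elements, and the polar parts return under $T^{-1}$ to within distance $1$ of where they began.
So $T$ preserves an index. For nuclear algebras, an equivariant form of this index determines the algebra.
For von Neumann algebras, it keeps a deformation of $T$ bijective until it becomes multiplicative.

The related theory of algebras which are close inside a fixed $\B(H)$ goes back to Kadison and Kastler \cite{KK} and Christensen \cite{Chr}.
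Recent work on small perturbations includes a preprint on the strong Kadison--Kastler conjecture \cite{OAI}
and the Ulam stability results of Alekseev, Farah and Thom \cite{AFT}.
Some hypothesis on $A$ is unavoidable, because of the non-separable examples of Choi and Christensen \cite{CC}.

\medskip
A linear bijection $T:A\to B$ between C*-algebras will be called \emph{admissible} if $\|T\|_{cb}\le1$ and $\kappa:=\|T^{-1}\|_{cb}<\sqrt2$.
Such a map exists exactly when $d_{cb}(A,B)<\sqrt2$.
Then $\kappa^{-1}T^{-1}$ and $T^{**}$ are also admissible.
We write $T$ for the map obtained by applying $T$ to each entry of a matrix.

For unital $A$, let $\hat A$ be the C*-algebra of adjointable operators on the Hilbert module $\ell^2\otimes A$.
It consists of the matrices over $A$ with uniformly bounded finite sections, in which each row and column is the norm limit of its truncations.
Hence if $B$ is also unital, an admissible map $T:A\to B$ induces an admissible map $T:\hat A\to\hat B$.
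The latter is a bimodule map over the scalar matrices $\B(\ell^2)$.
We freely identify $\ell^2\oplus\ell^2$ and $\mathbb C\oplus\ell^2$ with $\ell^2$.

We will use the following known results.
If $M$ is a concretely represented von Neumann algebra, every normal completely bounded map $M\to\B(H)$ has the form $x\mapsto V^*(1\otimes x)W$,
where $1\otimes x$ is a multiple of the given representation (Haagerup; see \cite{BL}).
Two C*-algebras which are isomorphic as Banach algebras are $*$-isomorphic \cite{Gar}.
Kasparov's stabilization theorem \cite{Kas} says that $E\oplus(\ell^2\otimes A)\cong\ell^2\otimes A$ for every countably generated Hilbert $A$-module $E$.
Three further theorems are stated where they are needed.

\section{Isometries}

The goal of this section is Theorem~\ref{T:index}, which plays the role of the index theorem for pairs of projections in \cite{Dav}.
The column test in the next lemma is due to Ricard and Roydor \cite{RR}, who used it to show that unitaries have invertible images.
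What we need in addition is the estimate for the polar part.

\begin{lem}\label{L:polar}
Let $T:A\to B$ be an admissible map between unital C*-algebras, and set $\gamma=\sqrt{\kappa^2-1}<1$.
If $u\in A$ is an isometry, then $T(u)^*T(u)\ge1-\gamma^2$, and the isometry $v=T(u)|T(u)|^{-1}$ satisfies
\[
 \|T^{-1}(v)-u\|\le\gamma .
\]
If $u$ is unitary, then $T(u)$ is invertible.
\end{lem}

\begin{proof}
Suppose that $y\in B$ and $y^*y\le1-T(u)^*T(u)$. Let $x=T^{-1}(y)$. Then
\[
 1+\|x\|^2=\left\|\begin{bmatrix}u\\x\end{bmatrix}\right\|^2
 \le\kappa^2\left\|\begin{bmatrix}T(u)\\y\end{bmatrix}\right\|^2\le\kappa^2 .
\]
Therefore $\|y\|\le\|x\|\le\gamma$.
The choice $y=(1-|T(u)|^2)^{1/2}$ gives the first claim.
For the second, take $y=v-T(u)$. This is allowed since
\[
 y^*y=(1-|T(u)|)^2\le1-|T(u)|^2 .
\]
When $u$ is unitary, the same argument with rows gives $T(u)T(u)^*\ge1-\gamma^2$.
\end{proof}

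If $x$ is left invertible in a unital C*-algebra, let $\ind x$ be the Murray--von Neumann class of the cokernel projection $1-x(x^*x)^{-1}x^*$.
It is zero exactly when $x$ is invertible, and $x$ has the same index as its polar part.
If $p$ and $q$ are projections with $\|p-q\|<1$, the partial isometry in the polar decomposition of $qp$ lies in the algebra and makes them equivalent.
So the index is constant along any norm continuous path of left invertible elements.

\begin{thm}\label{T:index}
Let $T:A\to B$ be an admissible map between unital C*-algebras, and let $u,u'\in A$ be isometries.
\begin{enumerate}
\item If $v$ is the polar part of $T(u)$, then $\ind T^{-1}(v)=\ind u$.
\item $\ind T(u)=\ind T(u')$ if and only if $\ind u=\ind u'$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{L:polar}, every point on the segment from $u$ to $T^{-1}(v)$ is at distance less than $1$ from the isometry $u$, and so is left invertible.
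This proves (1).

Suppose that $\ind u=\ind u'$. Choose $w$ with $w^*w=1-uu^*$ and $ww^*=1-u'u'^*$.
Then $g=u'u^*+w$ is unitary and $gu=u'$.
If $R_t\in M_2(\mathbb C)$ is the rotation through angle $t$, then
\[
 U_t=(g\oplus1)R_t(u\oplus1)R_t^*,\qquad 0\le t\le\tfrac\pi2,
\]
is a path of isometries in $M_2(A)$ from $u'\oplus1$ to $g\oplus u$.
By the lemma, $T(U_t)$ is a path of left invertible elements from $T(u')\oplus T(1)$ to $T(g)\oplus T(u)$,
and both $T(1)$ and $T(g)$ are invertible.
Hence $\ind T(u')=\ind T(u)$.

For the converse, apply what was just proved to $\kappa^{-1}T^{-1}$ and the polar parts of $T(u)$ and $T(u')$. Then use (1).
\end{proof}

\begin{cor}\label{C:detect}
Let $T:A\to B$ be admissible. If one of the algebras is unital, so is the other.
In that case, an isometry $u\in\hat A$ is unitary whenever $T(u)$ is invertible.
\end{cor}

\begin{proof}
By symmetry, assume that $A$ is unital.
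Lemma~\ref{L:polar} applied to $T^{**}$ shows that $T(1)\in B$ is invertible in $B^{**}$.
So the C*-algebra generated by $T(1)$ contains the unit of $B^{**}$, and $B$ is unital.
For the second claim, apply Theorem~\ref{T:index}(2) to $T:\hat A\to\hat B$ with $u'=1$.
\end{proof}

\section{Distance between von Neumann algebras}

Let $M$ be a von Neumann algebra.
Call a normal completely bounded map $\Phi:M\to\B(H)$ \emph{regular} if $\Phi(1)$ is invertible and there is a $\delta>0$ such that
\[
 \Phi(u)^*\Phi(u)\ge\delta^2\quad\text{for all isometries } u\in\B(\ell^2)\wten M .
\]
Lemma~\ref{L:polar}, applied to $\B(\ell^2)\wten M$, shows that a normal admissible map between von Neumann algebras is regular.
We begin by describing regular maps.

Let $J$ be a self-adjoint unitary on a Hilbert space $K$, with eigenspaces $K_\pm$.
An idempotent $Q$ is \emph{adapted} to $J$ if, for some $\ep>0$,
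\[
 \ip{J\xi,\xi}\ge\ep\|\xi\|^2 \text{ on } \ran Q
 \quad\text{and}\quad
 \ip{J\zeta,\zeta}\le-\ep\|\zeta\|^2 \text{ on } \ker Q .
\]
The next lemma is the standard Lyapunov argument; see \cite{DK}.

\begin{lem}\label{L:lyap}
If $Q$ is adapted to $J$, then $\re J(2Q-1)\ge\ep$ for some $\ep>0$.
Conversely, suppose that $D\in\B(K)$ and $\re JD\ge\ep>0$.
Then the spectrum of $D$ misses the imaginary axis.
The Riesz idempotent of $D$ for the right half plane is adapted to $J$, and is a norm limit of polynomials in $D$.
\end{lem}

\begin{proof}
For $\xi\in\ran Q$ and $\zeta\in\ker Q$, we have
\[
 \re\ip{J(2Q-1)(\xi+\zeta),\xi+\zeta}=\ip{J\xi,\xi}-\ip{J\zeta,\zeta},
\]
which gives the first claim.

For real $t$, $\re J(D-it)=\re JD\ge\ep$, so $D-it$ is invertible.
The Riesz idempotent is an integral over the boundary of a large half disc.
This contour lies in the unbounded component of the resolvent set, where the resolvent is a norm limit of polynomials in $D$.
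If $\xi$ is in the range of the idempotent, then $\xi_t=e^{-tD}\xi\to0$ as $t\to\infty$. Thus
\[
 \ip{J\xi,\xi}=\int_0^\infty2\re\ip{JD\xi_t,\xi_t}\,dt
 \ge2\ep\int_0^\infty e^{-2t\|D\|}\|\xi\|^2\,dt=\frac{\ep}{\|D\|}\|\xi\|^2 .
\]
For the kernel, replace $J$ and $D$ by $-J$ and $-D$.
\end{proof}

\begin{lem}\label{L:form}
Let $\pi$ be a normal unital representation of $M$ on $K$, and let $J\in\pi(M)'$ be a self-adjoint unitary.
Write $\pi=\pi_+\oplus\pi_-$ on $K_+\oplus K_-$.
Let $Q_1$ and $Q_2$ be adapted to $J$.
Suppose that $V^*:K\to H$ is surjective with kernel $\ker Q_1$, and that $W:H\to K$ is injective with range $\ran Q_2$.
Then
\begin{equation}\label{E:form}
 V^*\pi(x)W=a\big(\pi_+(x)+Z\pi_-(x)Y\big)b ,
\end{equation}
where $a$ and $b$ are invertible and $\|Y\|,\|Z\|<1$.
In particular, this map is regular.
\end{lem}

\begin{proof}
Let $Q$ be adapted.
Its range is the graph of a strict contraction $Y$ from a closed subspace $K_+^0\subset K_+$ into $K_-$.
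Its kernel is the graph of a strict contraction $-Z$ from a closed subspace $K_-^0\subset K_-$ into $K_+$.
Extend $Y$ and $Z$ by zero.
The operator $\left[\begin{smallmatrix}1&-Z\\Y&1\end{smallmatrix}\right]$ is invertible, and it maps $K_+^0\oplus K_-^0$ onto $\ran Q+\ker Q=K$.
Hence $K_\pm^0=K_\pm$.

Take $Z$ from $Q_1$ and $Y$ from $Q_2$.
Comparing kernels and ranges, we get $V^*=a\,[\,1\ \ Z\,]$ and $W=\left[\begin{smallmatrix}1\\Y\end{smallmatrix}\right]b$ with $a,b$ invertible.
This is \eqref{E:form}.
The middle factor is invertible at $x=1$, and is bounded below by $1-\|Z\|\,\|Y\|$ at any isometry in $\B(\ell^2)\wten M$.
\end{proof}

Every regular map arises in this way.
The separation argument below is a relative of the S-procedure in robust control \cite{MT}.

\begin{prop}\label{P:regular}
Let $\Phi:M\to\B(H)$ be regular.
Then $\Phi(x)=V^*\pi(x)W$, where $\pi$ is a faithful normal unital representation and
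the idempotent $P=W\Phi(1)^{-1}V^*$ is adapted to a self-adjoint unitary $J\in\pi(M)'$.
Consequently $\Phi$ has the form \eqref{E:form}.
\end{prop}

\begin{proof}
Write $\Phi(x)=V^*\pi(x)W$ with $\pi$ faithful, normal and unital, and identify $M$ with $\pi(M)$.
Since $V^*W$ is invertible, $P$ is an idempotent with $\ran P=\ran W$ and $\ker P=\ker V^*$.
If $\ker P=0$, take $J=1$.
Otherwise let $\Sigma_+$ and $\Sigma_-$ be the sets of states $r\mapsto\ip{(1\otimes r)\xi,\xi}$ on $M'$
given by unit vectors $\xi$ in $\ell^2\otimes\ran P$ and $\ell^2\otimes\ker P$, respectively.
These sets are convex. We claim that they are a positive distance apart.

Let $\omega\in\Sigma_+$ and $\omega'\in\Sigma_-$ be given by $\xi=(1\otimes W)h$ and $\zeta$.
In the standard form of $M'$, they are given by unit vectors $\xi_0,\zeta_0$ with $\|\xi_0-\zeta_0\|^2\le\|\omega-\omega'\|$ \cite[Lemma 2.10]{Haa}.
The maps $r\xi_0\mapsto(1\otimes r)\xi$ and $r\zeta_0\mapsto(1\otimes r)\zeta$ extend to partial isometries $w_1,w_2$ which intertwine the actions of $M'$.
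So $x=w_2w_1^*$ is a contraction in $\B(\ell^2)\wten M$, and $\ip{x\xi,\zeta}=\ip{\xi_0,\zeta_0}$.
The column $u$ with entries $x$ and $(1-x^*x)^{1/2}$ is an isometry, and
\[
 \|u\xi-(\zeta\oplus0)\|^2=2-2\re\ip{\xi_0,\zeta_0}\le\|\omega-\omega'\| .
\]
Since $1\otimes V^*$ annihilates $\zeta$,
\[
 \frac{\delta}{\|W\|}\le\delta\|h\|\le\|\Phi(u)h\|\le\|V\|\,\|\omega-\omega'\|^{1/2} .
\]
This proves the claim.

By the Hahn--Banach theorem, a self-adjoint $J_0\in M'$ strictly separates the two sets.
After adding a scalar and rescaling, we may assume that it takes values at least $2$ on $\Sigma_+$ and at most $-2$ on $\Sigma_-$.
Let $J=2\chi_{[0,\infty)}(J_0)-1$ and $J_1=J_0+J$.
Then $J_1=J|J_1|$ is invertible, and takes values at least $1$ on $\Sigma_+$ and at most $-1$ on $\Sigma_-$.
Replace $W$ by $|J_1|^{1/2}W$ and $V$ by $|J_1|^{-1/2}V$.
This does not change $\Phi$, and the new idempotent $|J_1|^{1/2}P|J_1|^{-1/2}$ is adapted to $J$.
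\end{proof}

Now the index is used to show that bijectivity persists along a path of regular maps.

\begin{lem}\label{L:path}
Let $M$ and $N$ be von Neumann algebras, and let $A\subset M$ be a C*-subalgebra containing the unit.
Let $\Phi_t:M\to N$, $0\le t\le1$, be a path of regular maps which is continuous in the cb norm.
Suppose that $\Phi_0(x)=T(x)T(1)^{-1}$ for $x\in A$, where $T:A\to N$ is admissible.
Then each $\Phi_t|_A$ is a bijection onto $N$ with completely bounded inverse.
\end{lem}

\begin{proof}
Fix $t$ and write $\Phi_t$ in the form \eqref{E:form}.
Suppose that $\pi_+(c)=0$ for some non-zero $c\in A$.
By the stabilization theorem, there is an isometry $u\in\hat A$ whose cokernel is isomorphic to the Hilbert module $\overline{cA}$.
Then $1-uu^*\ne0$, and its matrix entries lie in the closed ideal of $A$ generated by $c$.
Hence $\pi_+(u)$ is unitary, and \eqref{E:form} shows that $\Phi_t(u)$ is invertible.
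Since $s\mapsto\Phi_s(u)$ is a path of left invertible operators, $\Phi_0(u)$ is invertible too.
This contradicts Corollary~\ref{C:detect}.

So $\pi_+$ is faithful on $A$, and thus completely isometric there.
By \eqref{E:form}, $\Phi_t|_A$ is completely bounded below.
Along a continuous path of operators which are bounded below, surjectivity is both an open and a closed condition.
It holds at $t=0$, and hence for all $t$.
\end{proof}

To find the right path, we use the averaging theorem of \cite{CS}; see also \cite[\S1.7]{SS}.

\begin{thm}[Christensen, Sinclair]\label{T:CS}
For every von Neumann algebra $M$ there is a net of families $(r_{\alpha j})_j$ in $M$, with $\sum_jr_{\alpha j}r_{\alpha j}^*=1$, having the following property.
For every completely bounded $\psi:M\to M$ and every $x\in M$, the weak* limit
\[
 \bar\psi(x)=\lim_\alpha\sum_j\psi(xr_{\alpha j})r_{\alpha j}^*
\]
exists, and $\bar\psi(x)=\bar\psi(1)x$.
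\end{thm}

Averaging the projection in a dilation is an idea of Christensen \cite{Chr}.
As $M$ need not be injective, the average need not commute with $M$.
However it behaves as if it did when tested against module maps, and this is enough.

\begin{prop}\label{P:deform}
Let $T:M\to N$ be a normal admissible map between von Neumann algebras.
Then there is a cb norm continuous path of regular maps $\Theta_t:M\to N$ such that $\Theta_0(x)=T(x)T(1)^{-1}$ and $\Theta_1$ is an algebra isomorphism.
\end{prop}

\begin{proof}
Represent $N$ on $H$, and apply Proposition~\ref{P:regular} to $\Phi(x)=T(x)T(1)^{-1}$.
Identify $M$ with $\pi(M)\subset\B(K)$. Then $\Phi(x)=V^*xW$, $V^*W=1$, and $P=WV^*$ is adapted to $J\in M'$.
Let $L$ be the weak* closed algebra generated by $M$ and $P$. Since
\[
 V^*x_0Px_1P\cdots Px_nW=\Phi(x_0)\Phi(x_1)\cdots\Phi(x_n),
\]
we have $V^*LW\subset N$.

Set $P_\alpha=\sum_jr_{\alpha j}Pr_{\alpha j}^*$. After passing to a subnet, $P_\alpha$ converges weak* to some $\bar P\in L$.
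By Lemma~\ref{L:lyap}, $\re J(2P-1)\ge\ep>0$.
Because $J$ commutes with $M$, the same inequality holds for each $P_\alpha$, and so for $\bar P$.
Let $Q_t$ be the Riesz idempotent of $2((1-t)P+t\bar P)-1$ for the right half plane.
By Lemma~\ref{L:lyap}, this is a norm continuous path of adapted idempotents in $L$, and $Q_0=P$.
Nearby idempotents $Q',Q''$ are intertwined by the invertible element $Q''Q'+(1-Q'')(1-Q')$.
Hence $Q_t=g_tPg_t^{-1}$ for a norm continuous path $g_t$ of invertible elements of $L$ with $g_0=1$. Define
\[
 \Phi_{s,t}(x)=V^*g_s^{-1}xg_tW\quad\text{for } 0\le s,t\le1 .
\]
These maps take values in $N$, and are regular by Lemma~\ref{L:form}.
By Lemma~\ref{L:path} with $A=M$, each is a bijection of $M$ onto $N$ with completely bounded inverse.
Put $\Theta_t=\Phi_{t,t}$, $Q=Q_1$ and $g=g_1$.
The surjectivity of $\Theta_1$ gives $QLQ=QMQ$.
It remains to prove that $\Theta_1$ is multiplicative.

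Let $\F$ be the space of weak* continuous completely bounded maps $F:L\to M$ such that $F(zx)=F(z)x$ for $z\in L$ and $x\in M$.
For $F\in\F$ and $z\in L$, apply Theorem~\ref{T:CS} to $\psi(x)=F(zxP)$. We get
\[
 \bar\psi(x)=\lim_\alpha F(zxP_\alpha)=F(zx\bar P) ,
\]
and so $F(zx\bar P)=F(z\bar P)x$.
Thus $z\mapsto F(z\bar P)$ belongs to $\F$.
Since $Q$ is a norm limit of polynomials in $\bar P$, it follows that $z\mapsto F(zQ)$ belongs to $\F$.

Next we construct $F\in\F$ with $F(Q)=1$. Let
\[
 F_0(z)=\Phi_{1,0}^{-1}(V^*g^{-1}zW)\quad\text{for } z\in L .
\]
As $V^*g^{-1}Q=V^*g^{-1}$, we have $F_0(Qx)=x$ for $x\in M$.
The map $\Phi_{1,0}^{-1}$ is normal and completely bounded, so $F_0(z)=V_0^*(1\otimes z)W_0$ for some bounded operators $V_0,W_0$.
Let $\bar W$ be a weak* cluster point of the bounded net $\sum_j(1\otimes r_{\alpha j})W_0r_{\alpha j}^*$.
By Theorem~\ref{T:CS} applied to $x\mapsto F_0(zx)$,
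\[
 F(z):=V_0^*(1\otimes z)\bar W=\lim_\alpha\sum_jF_0(zr_{\alpha j})r_{\alpha j}^*
\]
defines a right $M$-module map into $M$.
The first formula shows that $F\in\F$, and the second shows that $F(Q)=1$.

Now $G(z)=F(zQ)$ belongs to $\F$, and satisfies $G(zQ)=G(z)$ and $G(Q)=1$.
Hence $G(QxQ)=G(Qx)=x$ for $x\in M$.
In particular, $G$ is injective on $QMQ=QLQ$. For $x,y\in M$,
\[
 G(QxQyQ)=G(QxQy)=G(QxQ)y=xy=G(QxyQ) .
\]
Therefore $QxQyQ=QxyQ$.
Multiplying by $V^*g^{-1}$ on the left and $gW$ on the right yields $\Theta_1(x)\Theta_1(y)=\Theta_1(xy)$.
\end{proof}

Applying this to $T^{**}$, and using \cite{Gar}, we obtain a result for all C*-algebras.
Recall that a C*-algebra is nuclear if and only if its second dual is injective; see \cite{BO}.

\begin{cor}\label{C:bidual}
If $A$ and $B$ are C*-algebras with $d_{cb}(A,B)<\sqrt2$, then $A^{**}$ and $B^{**}$ are $*$-isomorphic.
In particular, if $A$ is nuclear, so is $B$.
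\end{cor}

One more application of Lemma~\ref{L:path} removes the assumption of normality.

\begin{thm}\label{T:vN}
Let $N$ be a von Neumann algebra and let $A$ be a C*-algebra.
If $d_{cb}(A,N)<\sqrt2$, then $A$ and $N$ are $*$-isomorphic.
\end{thm}

\begin{proof}
Let $T:A\to N$ be admissible. By Corollary~\ref{C:detect}, $A$ is unital.
Let $\Theta_t:A^{**}\to N^{**}$ be the path given by Proposition~\ref{P:deform} for $T^{**}$.
Let $q:N^{**}\to N$ be the normal $*$-homomorphism extending the identity map of $N$.
The maps $q\Theta_t:A^{**}\to N$ are regular, and $q\Theta_0(x)=T(x)T(1)^{-1}$ for $x\in A$.
By Lemma~\ref{L:path}, the bounded homomorphism $q\Theta_1|_A$ is a bijection onto $N$.
So $A$ and $N$ are $*$-isomorphic by \cite{Gar}.
\end{proof}

\section{Distance between nuclear C*-algebras}

The plan is to record a $*$-homomorphism into $A$ as the cokernel of an isometry, and move it to $B$ using Theorem~\ref{T:index}.
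Throughout this section, $T:A\to B$ is an admissible map between unital C*-algebras, and $C$ is a separable unital nuclear C*-algebra.

Fix a dense sequence $(c_k)$ in the unit ball of $C$.
For unital completely positive maps $\phi,\phi':C\to A$, set
\[
 \rho(\phi,\phi')=\inf_{g\in U(A)}\ \sum_{k\ge1}2^{-k}\|g^*\phi(c_k)g-\phi'(c_k)\| .
\]
This pseudometric is complete.
Indeed, a Cauchy sequence has a subsequence with consecutive distances less than $2^{-n}$, and after conjugating its terms one at a time, this subsequence converges pointwise.
Let $[C,A]$ be the set of unital $*$-homomorphisms $C\to A$ modulo approximate unitary equivalence, that is, modulo $\rho=0$.
We need two classical theorems, found in \cite[Theorem 6]{Kas} and \cite[Corollary 2.3.4]{Ror}.

\begin{thm}[Kasparov]\label{T:Kas}
Let $\sigma:C\to\B(\ell^2)\subset\hat A$ be a faithful unital representation of infinite multiplicity, and let $\pi:C\to\hat A$ be a unital $*$-homomorphism.
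Then there are unitaries $w_n:(\ell^2\otimes A)^2\to\ell^2\otimes A$ such that
$\|w_n(\pi(c)\oplus\sigma(c))w_n^*-\sigma(c)\|\to0$ for all $c\in C$.
\end{thm}

\begin{thm}[Elliott]\label{T:Ell}
Let $A$ and $B$ be separable unital C*-algebras.
If there are unital $*$-homomorphisms $\phi:A\to B$ and $\psi:B\to A$ with $[\psi\phi]=[\id_A]$ and $[\phi\psi]=[\id_B]$, then $A$ and $B$ are $*$-isomorphic.
\end{thm}

A \emph{model} over $A$ consists of a unital representation $\sigma:C\to\B(\ell^2)$ and a sequence of unitaries
\[
 w_n=[\,\xi_n\ \ u_n\,]:A\oplus(\ell^2\otimes A)\to\ell^2\otimes A
\]
such that $\|\sigma(c)u_n-u_n\sigma(c)\|\to0$ for all $c\in C$.
Its \emph{compressions} are the unital completely positive maps $\phi_n(c)=\xi_n^*\sigma(c)\xi_n$ from $C$ to $A$.
The projections $\xi_n\xi_n^*=1-u_nu_n^*$ asymptotically commute with $\sigma(C)$. Hence
\begin{equation}\label{E:intertwine}
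 \|\sigma(c)\xi_n-\xi_n\phi_n(c)\|\to0\quad\text{for all } c\in C,
\end{equation}
and $(\phi_n)$ is asymptotically multiplicative.
The model \emph{represents} a $*$-homomorphism $\phi$ if $\rho(\phi_n,\phi)\to0$.
Every unital $*$-homomorphism $\phi:C\to A$ is represented by some model.
To see this, apply Theorem~\ref{T:Kas} to $\pi=\phi\oplus\sigma$, and use $\sigma\oplus\sigma\cong\sigma$.

As in Paschke's duality \cite{Pas}, the index will be computed in a relative commutant. Let
\[
 \fA_\sigma=\big(\ell^\infty(\hat A)/c_0(\hat A)\big)\cap\sigma(C)' .
\]
A model determines an isometry $u=(u_n)$ in $\fA_\sigma$, with cokernel projection $(\xi_n\xi_n^*)$.

\begin{lem}\label{L:models}
Two models over $A$ with the same representation $\sigma$ have $\ind u=\ind u'$ in $\fA_\sigma$ if and only if $\rho(\phi_n,\phi_n')\to0$.
\end{lem}

\begin{proof}
If $\rho(\phi_n,\phi'_n)\to0$, there are unitaries $g_n\in A$ with $g_n\phi_n(c)-\phi_n'(c)g_n\to0$ for all $c$.
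By \eqref{E:intertwine}, $(\xi_n'g_n\xi_n^*)$ lies in $\fA_\sigma$. It implements an equivalence between the two cokernel projections.

Conversely, let $(z_n)\in\fA_\sigma$ implement such an equivalence, and put $g_n=\xi_n'^*z_n\xi_n\in A$.
Then $g_n^*g_n\to1$ and $g_ng_n^*\to1$.
Again by \eqref{E:intertwine}, $g_n\phi_n(c)-\phi_n'(c)g_n\to0$.
For large $n$, replace $g_n$ by its polar part, which is unitary.
\end{proof}

Since $T:\hat A\to\hat B$ is a $\B(\ell^2)$-bimodule map, it induces an admissible map from $\fA_\sigma$ onto the corresponding algebra $\fB_\sigma$.
This lets us move a model from $A$ to $B$.
Let $v_n$ be the polar part of $T(u_n)$.
By Lemma~\ref{L:polar}, the $T(u_n)$ are uniformly bounded below, so $(v_n)$ is the polar part of $T(u)$ in $\fB_\sigma$.
Also $T(w_n)=[\,T(\xi_n)\ \ T(u_n)\,]$ is invertible.
A column operation shows that
\[
 [\,(1-v_nv_n^*)T(\xi_n)\ \ \ T(u_n)\,]
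\]
is invertible as well.
Its two blocks have orthogonal ranges, so its polar part is a unitary of the form $[\,\eta_n\ \ v_n\,]$.
These unitaries, together with $\sigma$, form a model over $B$. We call it the \emph{transport} of the given model.

\begin{prop}\label{P:transport}
An admissible map $T:A\to B$ induces bijections $T_*:[C,A]\to[C,B]$ for all separable unital nuclear C*-algebras $C$.
They are natural: if $\chi:C'\to C$ is a unital $*$-homomorphism between such algebras, then $T_*[\phi\chi]=(T_*[\phi])\circ\chi$.
\end{prop}

\begin{proof}
Take two models over $A$ with compressions $\phi_n,\phi_n'$, and let $\psi_n,\psi_n'$ be the compressions of their transports.
We first show that
\begin{equation}\label{E:well}
 \rho(\phi_n,\phi_n')\to0\quad\text{implies}\quad\rho(\psi_n,\psi_n')\to0 .
\end{equation}
Replace both representations by $\sigma\oplus\sigma'$, and the isometries by $u_n\oplus1$ and $1\oplus u_n'$.
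Since $T(1)$ is invertible, this changes none of the four sequences of compressions.
So we may assume that $\sigma=\sigma'$.
Then \eqref{E:well} follows from Lemma~\ref{L:models} and Theorem~\ref{T:index}(2), applied to $T:\fA_\sigma\to\fB_\sigma$.

Given a unital $*$-homomorphism $\phi:C\to A$, choose a model which represents it.
Any two subsequences of this model also represent $\phi$, so \eqref{E:well} shows that $(\psi_n)$ is $\rho$-Cauchy.
(This use of subsequences is familiar in classification theory; see \cite{Gabe}.)
Its limit $\psi$ is a $*$-homomorphism, because $(\psi_n)$ is asymptotically multiplicative.
By \eqref{E:well}, the class $T_*[\phi]:=[\psi]$ depends only on $[\phi]$.

Let $S=\kappa^{-1}T^{-1}$.
The transported model represents $\psi$, and transporting it by $S$ gives the polar part of $T^{-1}(v)$, where $v=(v_n)$.
By Theorem~\ref{T:index}(1), this has the same index as $u$.
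So by Lemma~\ref{L:models}, the resulting model represents $\phi$.
Thus $S_*T_*$ is the identity.
The transport does not change when the map is multiplied by a positive scalar, so the same argument shows that $T_*S_*$ is the identity.

Finally, replacing $\sigma$ by $\sigma\chi$ gives a model which represents $\phi\chi$, and its transport represents $\psi\chi$.
\end{proof}

We are ready to prove the theorem for nuclear algebras.

\begin{thm}\label{T:nuclear}
Let $A$ be a separable unital nuclear C*-algebra and let $B$ be a C*-algebra.
If $d_{cb}(A,B)<\sqrt2$, then $A$ and $B$ are $*$-isomorphic.
\end{thm}

\begin{proof}
Let $T:A\to B$ be admissible.
Then $B$ is separable, and it is unital and nuclear by Corollaries~\ref{C:detect} and~\ref{C:bidual}.
So Proposition~\ref{P:transport} applies with $C=A$ and with $C=B$.
Choose $\phi:A\to B$ and $\psi:B\to A$ such that $T_*[\id_A]=[\phi]$ and $T_*[\psi]=[\id_B]$.
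By naturality,
\[
 [\phi\psi]=T_*[\id_A\circ\psi]=[\id_B]
 \quad\text{and}\quad
 T_*[\psi\phi]=[\id_B\circ\phi]=T_*[\id_A] .
\]
As $T_*$ is injective, $[\psi\phi]=[\id_A]$. Now apply Theorem~\ref{T:Ell}.
\end{proof}

A simple example shows that neither Theorem~\ref{T:vN} nor Theorem~\ref{T:nuclear} holds with a larger constant.

\begin{ex}
Let $A$ be $\B(\ell^2)$ or $\mathcal O_2$, and choose isometries $s_1,s_2\in A$ with $s_1s_1^*+s_2s_2^*=1$.
Define $T:A\to A\oplus A$ by $T(x)=(xs_1,xs_2)$.
This is a complete contraction, with inverse $T^{-1}(y_1,y_2)=y_1s_1^*+y_2s_2^*$. At every matrix level,
\[
 \|y_1s_1^*+y_2s_2^*\|^2=\|y_1y_1^*+y_2y_2^*\|\le2\max\{\|y_1\|^2,\|y_2\|^2\} .
\]
So $d_{cb}(A,A\oplus A)\le\sqrt2$.
The two algebras are not isomorphic, because $A$ has trivial centre.
By our theorems, $d_{cb}(A,A\oplus A)=\sqrt2$.
\end{ex}

\begin{rem}
Theorem~\ref{T:nuclear} uses the unit of $A$ to produce isometries, while the small perturbation theorem of \cite{RR} also covers non-unital separable nuclear algebras.
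For those algebras, and for separable algebras which are not nuclear, our conclusion at distance less than $\sqrt2$ is only that of Corollary~\ref{C:bidual}.
We do not know whether the algebras themselves must be isomorphic.
\end{rem}

\end{document}
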